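\documentclass[12pt]{amsart}
\usepackage{mathrsfs, amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\RRR}{\mathscr{R}}
\newcommand{\YYY}{\mathscr{Y}}
\newcommand{\DDD}{\mathscr{D}}
\newcommand{\NNN}{\mathscr{N}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\xref}[1]{\textup{\ref{#1}}}
\renewcommand{\theenumi}{\textup{(\roman{enumi})}}
\renewcommand{\labelenumi}{\theenumi}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
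\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{stheorem}[equation]{Theorem}
\newtheorem{slemma}[equation]{Lemma}
\newtheorem{scorollary}[equation]{Corollary}
\newtheorem{sclaim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{setup}[subsection]{Setup}
\newtheorem{example}[subsection]{Example}
\newtheorem{sdefinition}[equation]{Definition}
\newtheorem{sremark}[equation]{Remark}

\begin{document}

\title{Multisections of conic bundles have exponential degree or general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \textit{multisection} of a conic bundle $f:X\to\PP^2$ is an irreducible surface in $X$ that dominates $\PP^2$. Iskovskikh conjectured that no multisection is rational if the discriminant is a very general curve of large degree $d$. For such a discriminant we prove that a rational, or just ruled, multisection has degree at least $2^{\lfloor d/12\rfloor}$, and that all multisections of degree less than $2^{\lfloor d/28\rfloor}$ are of general type. On the other hand, there is always a ruled multisection of degree at most $2^{d-1}$.
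\end{abstract}
\maketitle

\section{Introduction}

A \textit{multisection} of a conic bundle $f:X\to Z$ is an irreducible subvariety $S\subset X$ that is dominant and generically finite over $Z$. Its \textit{degree} is the degree of $S\to Z$. Up to birational equivalence, multisections depend only on the generic fiber. So in studying them one can replace a threefold $\QQ$-conic bundle by its standard form, which exists by \cite{Sarkisov} and is reached by the Sarkisov links constructed in \cite{P:links}.

The rationality problem for standard conic bundles over rational surfaces (see \cite{P:survey}) was recently settled in \cite{CKPZ}. The unirationality problem is open. By the criterion of Enriques \cite[Proposition~10.1.1]{IP}, such a threefold is unirational if and only if it has a rational multisection. Let $Z=\PP^2$ and let $\Delta$ be the discriminant curve, of degree $d$. Rational multisections exist for $d\le 8$ by the work of Koll\'ar and Mella \cite{KM}, and also for some special curves of arbitrarily large degree \cite{MM}. Iskovskikh conjectured that they do not exist if $\Delta$ is very general and $d$ is large (see \cite[\S~1]{DJR}). This would give a rationally connected variety that is not unirational.

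The closest result in this direction is due to Diller, Ji and Riedl \cite[Theorem~1.1]{DJR}: for very general $\Delta$ of degree $d\ge 18$ there is no rational multisection of degree two. Their proof uses the classification of rational double planes. Earlier, Koll\'ar \cite{Kollar:CY} excluded double sections whose branch curve has small degree. In this paper we exclude rational multisections up to a degree that is exponential in $d$, with no assumption on their singularities or branch curves. The first example below explains why an exponential threshold is natural.

\begin{example}
\label{ex:upper}
Let $f:X\to\PP^2$ be a standard conic bundle over $\CC$ with smooth discriminant $\Delta$ of degree $d$. Fix a point $o\in\Delta$ and let $\ell$ be the generic line through $o$. It is defined over a field $\CC(u)$. The conic bundle $f^{-1}(\ell)\to\ell$ has $d$ degenerate geometric fibers, and both components of the fiber over $o$ are defined over $\CC$. There are $2^{d-1}$ ways to choose one component in each of the other degenerate fibers. Hence some choice is defined over an extension $F/\CC(u)$ of degree at most $2^{d-1}$. The Brauer class of the generic conic is unramified on $\ell_F\simeq\PP^1_F$, and $\Br(\PP^1_F)=\Br(F)=0$ by Tsen's theorem. So there is a section over $\ell_F$. It sweeps out a ruled multisection of degree at most $2^{d-1}$.
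\end{example}

\begin{example}
\label{ex:diag}
Let $\varepsilon\in\CC$ be a transcendental number and let $\gamma:=x_1^3+x_2^3+1$. Consider the conic bundle over $\CC^2_{x_1,x_2}$ with equation
\[
y_0^2=y_1^2\prod_{j=1}^4\prod_{i=1}^s(\gamma-j\varepsilon-i\varepsilon^2)
+y_2^2\prod_{j=1}^4(\gamma-j\varepsilon-x_1\varepsilon^2).
\]
Each of its ruled multisections has degree at least $2^s$ (see Proposition~\ref{prop:diag}).
\end{example}

We call a hypersurface over $\CC$ \textit{very general} if it has an equation whose coefficients are algebraically independent over $\QQ$. The main theorem shows that the behavior in Example~\ref{ex:diag} is typical.

\begin{theorem}
\label{thm:main}
Let $f:X\to\PP^2$ be a standard conic bundle over $\CC$ whose discriminant is a very general curve of degree $d$. Let $S\subset X$ be a multisection of degree $N$.
\begin{enumerate}
\item
\label{main1}
If $S$ is birationally ruled \textup(for instance, rational\textup), then $N\ge 2^{\lfloor d/12\rfloor}$.
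\item
\label{main2}
If $S$ is not of general type, then $N\ge 2^{\lfloor d/28\rfloor}$.
\item
\label{main3}
More generally, if $S$ is covered by curves of genus $\le g$, then
\[
N\ge 2^{\lfloor d/(eq)\rfloor},
\]
where $q:=\max(4,\,2g+3)$ and $e$ is the least positive integer with $(e-1)(e-2)>2g$.
\end{enumerate}
\end{theorem}

By Example~\ref{ex:upper}, all three bounds are optimal up to the constant in the exponent. The proof also gives a restriction that holds in every degree.

\begin{corollary}
\label{cor:mon}
In the notation of Theorem~\xref{thm:main}, the monodromy group over $\PP^2$ of any birationally ruled multisection has a subquotient isomorphic to $(\ZZ/2)^{\lfloor d/12\rfloor}$.
\end{corollary}

It is not known whether every conic bundle surface over $\PP^1$ with a rational point is unirational over its ground field. This holds if there are at most seven degenerate fibers \cite{KM}. In general, the base change that produces a section must have very large degree.

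\begin{corollary}
\label{cor:surf}
For every $d\ge 3$ there is a conic bundle surface $\Sigma\to\PP^1$ over $\CC(u)$, with $d$ degenerate geometric fibers and a rational point, that has the following property. If $F/\CC(u)$ is a finite extension and a non-constant morphism $\beta:\PP^1_F\to\PP^1_F$ lifts to $\Sigma_F$, then
\[
[F:\CC(u)]\cdot\deg\beta\ge 2^{\lfloor d/12\rfloor}.
\]
\end{corollary}

The method is not limited to threefolds.

\begin{theorem}
\label{thm:higher}
Let $m\ge 2$ and let $X\subset\PP^2\times\PP^m$ be a very general hypersurface of bidegree $(2,n)$. Then every uniruled multisection of $X\to\PP^m$ has degree at least $2^{\lfloor n/(4m+4)\rfloor}$.
\end{theorem}

We do not prove Iskovskikh's conjecture. Our argument treats rational and ruled surfaces alike, and by Example~\ref{ex:upper} no such argument can go beyond degree $2^{d-1}$. Note also that we bound the degree of a multisection, and not the degree of an arbitrary dominant map $\PP^3\dashrightarrow X$.

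Here is the idea of the proof of \ref{main1}. Let $\Delta$ collapse onto a multiple of a smooth cubic $\Gamma$. After rescaling the normal direction one sees the surface $\Gamma\times\PP^1$. We arrange the branches of $\Delta$ in four clusters, each having $s$ members, along four curves $\Gamma\times\{c\}$. A rational curve cannot move along $\Gamma$, so the rulings of $S$ degenerate to genus zero covers of $\PP^1$. Such a cover has a simple sheet over one of the four clusters. This sheet selects a component of the degenerate conic over all $s$ branches at once. The monodromy along $\Gamma$ permutes the $2^s$ selections transitively, so $S$ has at least $2^s$ sheets.

The existence of the simple sheet is an elementary algebraic form of the islands theorem of Ahlfors \cite{Ahlfors}; see \cite{Benedetto} for a non-archimedean version. We also use the classical degeneration of \'etale double covers to covers ramified at nodes \cite{B:Prym}.

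\section{Preliminaries}

All fields have characteristic zero.

\subsection{Notation}
\begin{itemize}
\item
$k$ is an algebraically closed field, $K=k((\pi))$, $\OOO_K=k[[\pi]]$, and $\bar K$ is an algebraic closure of $K$.
\item
To \textit{enlarge} $K$ means to replace it by a finite extension $k((\pi^{1/n}))$, whose uniformizer is again denoted by $\pi$.
\item
$L^*/2$ is the group of square classes of a field $L$.
\item
$(a,b)\in\Br(L)$ is the class of the conic $y_0^2=ay_1^2+by_2^2$. Classes of this form are called \textit{conic classes}. A conic class is zero if and only if the conic has an $L$-point.
\end{itemize}

\subsection{Residues}
\label{ss:res}
A discrete valuation $v$ of $L$ with residue field $\kappa(v)$ defines the residue map $\partial_v:\Br(L)[2]\to\kappa(v)^*/2$. It sends $(a,b)$ to the reduction of $(-1)^{v(a)v(b)}a^{v(b)}b^{-v(a)}$. We use the following standard facts (see \cite{CTS}, and \cite{AM} for the last one).
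\begin{enumerate}
\item
\label{res1}
Residues commute with extensions of discretely valued fields of ramification index one.
\item
\label{res2}
If $A$ is a regular local ring of dimension $\le 2$, then $\Br(A)[2]$ is the subgroup of $\Br(\Frac A)[2]$ formed by the classes with trivial residue at all primes of height one.
\item
\label{res3}
Let $X\to\PP^2$ be a standard conic bundle with smooth non-empty discriminant $\Delta$. Then the class of the generic fiber is unramified outside $\Delta$, and its residue along $\Delta$ is a non-zero element $\eta\in H^1(\Delta,\ZZ/2)$. Every such pair $(\Delta,\eta)$ occurs.
\end{enumerate}

\subsection{Splitting varieties}

\begin{sdefinition}
\label{def:cov}
A variety $S$ over $k$ is \textit{covered by curves of genus $\le g$} if there are a finitely generated extension $\kappa/k$, a smooth projective geometrically connected curve $C$ over $\kappa$ of genus $\le g$, and a $k$-embedding $k(S)\subset\kappa(C)$ whose image is not contained in $\kappa$.
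\end{sdefinition}

For $g=0$ this means that $S$ is uniruled. Cutting the parameter variety by general hyperplanes, we can always achieve $\trdeg(\kappa/k)=\dim S-1$. Then $\kappa(C)$ is finite over $k(S)$.

\begin{sremark}
\label{rem:cov}
Let $\kappa/k$ be finitely generated and let $D$ be a component of a geometrically connected projective nodal curve over $\kappa$ of arithmetic genus $\le g$. If there is a $k$-embedding $k(S)\subset\kappa(D)$ whose image is not algebraic over $\kappa$, then $S$ is covered by curves of genus $\le g$. Indeed, one can normalize $D$ and replace $\kappa$ by its algebraic closure in $\kappa(D)$.
\end{sremark}

\begin{sdefinition}
Let $\alpha\in\Br(k(\PP^m))$ be a conic class. A \textit{splitting variety} of $\alpha$ is a variety $S$ with a dominant generically finite map $S\dashrightarrow\PP^m$ such that $\alpha$ vanishes in $\Br(k(S))$. We denote by $\mu_g(\alpha)$ the infimum of the degrees $[k(S):k(\PP^m)]$ over all splitting varieties covered by curves of genus $\le g$.
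\end{sdefinition}

Every multisection of a conic bundle is a splitting variety of the class of its generic fiber. The number $\mu_g(\alpha)$ does not change under an isomorphism of algebraically closed ground fields. For a class defined over $K$, we compute $\mu_g$ over $\bar K$.

\subsection{Degenerations of covering families}

\begin{slemma}
\label{lemma:deg}
Let $\YYY$ be a flat projective $\OOO_K$-scheme whose generic fiber $Y$ is geometrically integral of dimension $m$. Let $Y_0$ be a component of multiplicity one of the special fiber. Let $S\dashrightarrow Y_{\bar K}$ be a dominant generically finite map, where $S$ is covered by curves of genus $\le g$. Then, after enlarging $K$, this map is defined over $K$ and there exist
\begin{enumerate}
\item
a discrete valuation ring $\OOO_F\supset\OOO_K$ with uniformizer $\pi$ and fraction field $F$, whose residue field $\kappa$ is finitely generated of transcendence degree $m-1$ over $k$;
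\item
a flat projective curve $\RRR$ over $\OOO_F$ with nodal special fiber $\RRR_0$ and smooth geometrically connected generic fiber $R$ of genus $\le g$;
\item
a dominant $\OOO_K$-morphism $\varphi:\RRR\to\YYY$ such that the induced embedding of function fields factors as $K(Y)\subset K(S)\subset F(R)$;
\item
a component $C_0\subset\RRR_0$ that dominates $Y_0$.
\end{enumerate}
In particular, the subfield $k(Y_0)\subset\kappa(C_0)$ is not algebraic over $\kappa$.
\end{slemma}

\begin{proof}
Enlarge $K$ so that $S$, the map, and a covering family with $m-1$ parameters are defined over $K$. We get finite extensions $K(Y)\subset K(S)\subset F(R)$, where $\trdeg(F/K)=m-1$. Extend the valuation of $K(Y)$ given by $Y_0$ to a valuation $w$ of an algebraic closure of $F(R)$. All finite extensions of $K$ and $F$ are taken inside this closure. The restriction of $w$ to $F$ is discrete. Let $\OOO_F$ be its ring.

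The morphism $R\to Y_F$ extends to some projective model of $R$ over $\OOO_F$. After a finite extension of $F$, any such model is dominated by a semistable one (see e.g.\ \cite{Liu}). This gives $\RRR$ and $\varphi$. Write $\pi=b\varpi^n$, where $b$ is a unit and $\varpi$ is a uniformizer of $\OOO_F$. The field $F(\pi^{1/n})=F(b^{1/n})$ is unramified over $F$. Adjoining $\pi^{1/n}$ to both $K$ and $F$, we may therefore assume that $\pi$ is a uniformizer of $\OOO_F$.

Let $P\in\RRR_0$ be the center of $w$. Then $\varphi(P)$ is the generic point of $Y_0$, so $\trdeg(\kappa(P)/k)\ge m$. On the other hand, $\trdeg(\kappa/k)\le\trdeg(F/K)=m-1$. Hence equality holds and $P$ is the generic point of a component $C_0$. Finally, $\kappa$ is a subfield of the residue field of $w$ on $F(R)$, which is finite over $k(Y_0)$. So $\kappa$ is finitely generated over $k$.
\end{proof}

The next fact is a variant of the usual specialization of uniruledness.

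\begin{scorollary}
\label{cor:spec}
Consider a smooth conic over the local ring of $\PP^m_{\OOO_K}$ at the generic point of the special fiber. Let $\alpha\in\Br(K(\PP^m))$ and $\alpha_0\in\Br(k(\PP^m))$ be the classes of its generic and special fibers. Then $\mu_g(\alpha)\ge\mu_g(\alpha_0)$.
\end{scorollary}

\begin{proof}
Let $S$ be a splitting variety of $\alpha$ of degree $N$ covered by curves of genus $\le g$. Apply Lemma~\ref{lemma:deg} with $\YYY=\PP^m_{\OOO_K}$. Restrict the valuation given by $C_0$ to $K(S)$ and let $L_0$ be the residue field. Then
\[
k(\PP^m)\subset L_0\subset\kappa(C_0),\qquad [L_0:k(\PP^m)]\le N.
\]
A $K(S)$-point of the conic reduces to an $L_0$-point. So $L_0$ is the function field of a splitting variety $S_0$ of $\alpha_0$. By Remark~\ref{rem:cov}, it is covered by curves of genus $\le g$.
\end{proof}

\section{Clusters of the discriminant}

This section contains the main argument.

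\begin{setup}
\label{setup:cl}
Let $m\ge 2$ and let $\gamma$, $h$ be forms of the same degree on $\PP^m_k$, where $\gamma$ is irreducible and does not divide $h$. Put $\Gamma:=\{\gamma=0\}$. Fix a non-zero element $\varepsilon\in\pi\OOO_K$ and put
\[
t:=\frac{\gamma}{\varepsilon h}\in K(\PP^m),\qquad
\YYY:=\{t_0\gamma=\varepsilon t_1h\}\subset(\PP^m\times\PP^1)_{\OOO_K}.
\]
Thus $t=t_1/t_0$ and the generic fiber of $\YYY$ is the graph of $t$. The special fiber is the reduced union of $\PP^m\times\{\infty\}$ and $Y_0:=\Gamma\times\PP^1$.

For $c\in k$, let $A_c$ be the local ring of $\YYY$ at the generic point of $\Gamma\times\{c\}$. It is regular of dimension two, with parameters $\pi$ and $t-c$. Its fraction field is $K(\PP^m)$ and its residue field is $k(\Gamma)$.
\end{setup}

\begin{definition}
\label{def:rank}
Let $\alpha\in\Br(K(\PP^m))$ be a conic class. A \textit{branch at $c$} is an element $u\in A_c$ such that $\pi$ and $u$ generate the maximal ideal. Then $A_c/(u)$ is a discrete valuation ring with uniformizer $\pi$ and residue field $k(\Gamma)$. Represent the residue of $\alpha$ at the prime $(u)$ by $\pi^na$, where $a$ is a unit of $A_c/(u)$. The reduction $\bar a\in k(\Gamma)^*/2$ is the \textit{limit residue} of $\alpha$ along $u$.

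We denote by $\rk_c(\alpha)$ the dimension over $\ZZ/2$ of the subgroup of $k(\Gamma)^*/2$ generated by the limit residues along all branches at $c$.
\end{definition}

When $K$ is enlarged, a branch remains a branch and keeps its limit residue. So $\rk_c(\alpha)$ does not decrease.

\begin{theorem}
\label{thm:crit}
In Setup~\xref{setup:cl}, assume that $\Gamma$ is not covered by curves of genus $\le g$. Put $q:=\max(4,\,2g+3)$. Let $\alpha\in\Br(K(\PP^m))$ be a conic class such that $\rk_{c_j}(\alpha)\ge s$ for distinct elements $c_1,\dots,c_q\in k$. Then $\mu_g(\alpha)\ge 2^s$.
\end{theorem}

We need two lemmas. The first one produces a simple sheet.

\begin{slemma}
\label{lemma:island}
Let $C$ be a non-empty reduced projective scheme of pure dimension one over a field $\kappa$, with $h^1(\OOO_C)\le g$. Let $t:C\to\PP^1_\kappa$ be a finite morphism and let $c_1,\dots,c_q\in\PP^1(\kappa)$ be distinct points, where $q=\max(4,\,2g+3)$. Then some scheme-theoretic fiber $t^{-1}(c_j)$ is reduced at one of its points.
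\end{slemma}

\begin{proof}
The sheaf $t_*\OOO_C$ is locally free of some rank $n\ge 1$. Its degree is $\chi(\OOO_C)-n\ge 1-g-n$. Since $t$ is generically \'etale, the determinant of the trace form is a non-zero section of $(\det t_*\OOO_C)^{-2}$. So it has at most $2n+2g-2$ zeros, counted with multiplicities. Its order at $c_j$ is at least the corank of the trace form on the algebra of the fiber. This corank is the dimension of the nilradical.

Suppose that no local factor of these $q$ algebras is a field. Then $n\ge 2$ and each nilradical has dimension at least $n/2$. Therefore,
\[
(q-4)n\le 4g-4.
\]
For $g=0$ this reads $0\le -4$. For $g\ge 1$ the left-hand side is $(2g-1)n\ge 4g-2$. In both cases we get a contradiction.
\end{proof}

The second lemma shows that a simple sheet forces large degree.

\begin{slemma}
\label{lemma:local}
Let $A_c\subset B$ be a local inclusion, where $B$ is a two-dimensional regular local ring with parameters $\pi$ and $t-c$, whose residue field is finite over $k(\Gamma)$. Let $L\subset\Frac B$ be a finite extension of $K(\PP^m)$ over which $\alpha$ vanishes. Then
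\[
[L:K(\PP^m)]\ge 2^{\rk_c(\alpha)}.
\]
\end{slemma}

\begin{proof}
Put $E_0:=k(\Gamma)$ and let $E_1$ be the residue field of $B$. Choose a coefficient field of $\hat A_c$ and extend it, by Hensel's lemma, to a coefficient field of $\hat B$. The map of completions becomes the inclusion
\[
E_0[[\pi,t-c]]\subset E_1[[\pi,t-c]].
\]
Let $Q:=\Frac\hat A_c$. For every finite extension $E/E_0$, the ring $Q\otimes_{E_0}E$ is a field, namely the fraction field of $E[[\pi,t-c]]$. Apply this to a Galois closure of $E_1/E_0$. By Galois theory, every field between $Q$ and $Q\otimes_{E_0}E_1=\Frac\hat B$ has the form $Q\otimes_{E_0}E$. In particular, for some $E$ we have
\begin{equation}
\label{eq:LQ}
L\cdot Q=Q\otimes_{E_0}E,\qquad [E:E_0]\le[L:K(\PP^m)].
\end{equation}

Thus $\alpha$ vanishes over the fraction field of $E[[\pi,t-c]]$. Let $u$ be a branch at $c$, with residue $\pi^na$ as in Definition~\ref{def:rank}. The elements $\pi$ and $u$ are parameters of $E[[\pi,t-c]]$ as well. Hence $u$ remains prime in this ring, with quotient $E[[\pi]]$. By \ref{ss:res}\ref{res1}, the element $\pi^na$ is a square in $E((\pi))$. So $\bar a$ is a square in $E$. This holds for all branches at $c$, and Kummer theory gives $[E:E_0]\ge 2^{\rk_c(\alpha)}$.
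\end{proof}

\begin{proof}[Proof of Theorem~\xref{thm:crit}]
\renewcommand{\qedsymbol}{}
Let $S$ be a splitting variety of $\alpha$ over $\bar K$ of degree $N$, covered by curves of genus $\le g$. Apply Lemma~\ref{lemma:deg} to $\YYY$ and $Y_0=\Gamma\times\PP^1$. The morphism $\varphi$ gives morphisms
\[
\psi:\RRR\longrightarrow\PP^m_{\OOO_F},\qquad t:\RRR\longrightarrow\PP^1_{\OOO_F}.
\]
Let $U\subset\RRR_0$ be the open set where $t\ne\infty$. Then $\psi(U)\subset\Gamma_\kappa$. Let $W\subset U$ be the set of points whose image under $U\to\Gamma_\kappa\to\Gamma$ is the generic point of $\Gamma$.
\end{proof}

\begin{sclaim}
\label{claim:W}
The set $W$ is non-empty, open and closed in $U$. The morphism $t$ is surjective.
\end{sclaim}

\begin{proof}
Let $D$ be a component of $\RRR_0$ that meets $W$. Then $\psi(D)\subset\Gamma_\kappa$ and $D\to\Gamma$ is dominant, so $k(\Gamma)\subset\kappa(D)$. By Remark~\ref{rem:cov} and the assumption on $\Gamma$, this subfield is algebraic over $\kappa$. In other words, $\psi$ contracts $D$ to a closed point of $\Gamma_\kappa$. Hence $D\cap U\subset W$. It follows that $W$ is a union of connected components of $U$.

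The generic point of $C_0$ lies in $W$, so $\psi$ contracts $C_0$. But $k(Y_0)=k(\Gamma)(t)$ is not algebraic over $\kappa$. Therefore $t$ is not constant on $C_0$. The image of $\RRR$ is closed and irreducible, meets the generic fiber of $\PP^1_{\OOO_F}$, and contains its special fiber. So it is the whole of $\PP^1_{\OOO_F}$.
\end{proof}

\begin{proof}[Proof of Theorem~\xref{thm:crit} \textup(continued\textup)]
Consider the Stein factorization
\[
t:\RRR\overset{\nu}{\longrightarrow}\RRR'\longrightarrow\PP^1_{\OOO_F}.
\]
Since $\RRR$ is normal, so is $\RRR'$, and $\nu$ is birational. Hence the special fiber $\RRR'_0$ has no embedded points and is generically reduced. Thus it is reduced. It is also geometrically connected, so $h^1(\OOO_{\RRR'_0})$ equals the genus of $R$.

The fibers of $\nu$ are connected. By Claim~\ref{claim:W}, we have $W=\nu^{-1}(W')$ for a non-empty open and closed subset $W'$ of the part of $\RRR'_0$ lying over $\Aff^1$. Let $C\subset\RRR'_0$ be the closure of $W'$, with reduced structure. It is a union of components of $\RRR'_0$, and
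\[
h^1(\OOO_C)\le h^1(\OOO_{\RRR'_0})\le g.
\]
By Lemma~\ref{lemma:island}, there are $c\in\{c_1,\dots,c_q\}$ and a point $r\in C$ over $c$ at which the fiber of $C\to\PP^1_\kappa$ is reduced. We have $r\in W'$, so $C=\RRR'_0$ near $r$. Therefore the maximal ideal of the two-dimensional local ring $B:=\OOO_{\RRR',r}$ is generated by $\pi$ and $t-c$.

Since $\nu^{-1}(r)\subset W$, the morphism $\varphi$ sends the whole fiber $\nu^{-1}(r)$ to the generic point of $\Gamma\times\{c\}$. So every element of $A_c$ is regular in a neighborhood of $\nu^{-1}(r)$. As $\nu_*\OOO_\RRR=\OOO_{\RRR'}$, we obtain a local inclusion $A_c\subset B$. The residue field of $B$ is finite over $\kappa$. Hence it is finitely generated of transcendence degree $m-1$ over $k$, and so it is finite over $k(\Gamma)$. Finally, $K(S)\subset F(R)=\Frac B$, and we may assume $K$ chosen so that $\alpha$ vanishes over $K(S)$. Lemma~\ref{lemma:local} gives $N\ge 2^s$.
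\end{proof}

\section{Proof of Theorem~\xref{thm:main}}

We degenerate in two steps. A very general curve is specialized to a nodal union of curves of degree $e$ and one residual curve. Then the curves of degree $e$ are collapsed onto a single one. We begin with the second step.

\begin{setup}
\label{setup:nodal}
Let $g$, $e$, $q$ be as in Theorem~\ref{thm:main}\ref{main3}. Put $s:=\lfloor d/(eq)\rfloor$ and $M:=qs$. We may assume that $s\ge 1$. Choose general ternary forms $\gamma,h,h_1,\dots,h_M$ of degree $e$ and a general form $p_0$ of degree $d-eM$, all with coefficients in $\bar\QQ$. Then $\Gamma=\{\gamma=0\}$ is a smooth curve of genus greater than $g$. Fix a transcendental number $\varepsilon\in\CC$ and put
\[
c(i):=\lceil i/s\rceil\in\{1,\dots,q\},\qquad
p_i:=\gamma-\varepsilon\,c(i)\,h-\varepsilon^2h_i\qquad(1\le i\le M).
\]
Let $\Delta_i:=\{p_i=0\}$ and $\Delta^\flat:=\Delta_0\cup\dots\cup\Delta_M$, where $\Delta_0$ may be empty. The curve $\Delta^\flat$ has degree $d$, it is nodal, and its components are smooth. Indeed, this is an open condition on $\varepsilon$, and it holds for $\varepsilon=1$ by generality.

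We identify $\CC$, over $\bar\QQ(\varepsilon)$, with an algebraic closure of $\bar\QQ((\varepsilon))$. Then every $\Delta_i$ with $i\ge 1$ has good reduction $\Gamma$. For $1\le i<M$, the $e^2$ points of $\Delta_i\cap\Delta_{i+1}$ reduce bijectively to
\[
\Gamma\cap\{h_i=h_{i+1}\}\quad\text{if $s\nmid i$},\qquad\qquad
\Gamma\cap\{h=0\}\quad\text{if $s\mid i$}.
\]
The sets of the first kind are disjoint from each other and from $\Gamma\cap\{h=0\}$. Since $e^2\ge 4$, we can choose two-element subsets $T_i\subset\Delta_i\cap\Delta_{i+1}$ so that, for every $j\in\{1,\dots,q\}$, the reductions
\begin{equation}
\label{eq:disj}
\bar T_{(j-1)s},\ \bar T_{(j-1)s+1},\ \dots,\ \bar T_{js}\quad\text{are pairwise disjoint.}
\end{equation}
Here $T_0=T_M=\varnothing$. Put $T:=\bigcup T_i$. Every component of $\Delta^\flat$ contains an even number of points of $T$.
\end{setup}

\begin{proposition}
\label{prop:nodal}
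Let $\alpha_0\in\Br(\CC(\PP^2))$ be a conic class. Assume that, for $1\le i\le M$, its residue along $\Delta_i$ has odd order exactly at the points of $T_{i-1}\cup T_i$. Then $\mu_g(\alpha_0)\ge 2^s$.
\end{proposition}

\begin{proof}
The class $\alpha_0$ comes from a conic class over $K(\PP^2)$ for a finite extension $K$ of $\bar\QQ((\varepsilon))$. We use Setup~\ref{setup:cl} with $k=\bar\QQ$. The function
\[
u_i:=\frac{p_i}{\varepsilon h}=t-c(i)-\varepsilon\,\frac{h_i}{h}
\]
is a branch at $c(i)$. The ring $A_{c(i)}/(u_i)$ is the local ring of the smooth model $\{p_i=0\}\subset\PP^2_{\OOO_K}$ at the generic point of its special fiber. On a smooth proper model, the divisor of the reduction of a function is the reduction of its divisor. So the limit residue $\bar a_i$ along $u_i$ has odd order exactly on $\bar T_{i-1}\cup\bar T_i$.

Fix $j$ and let $I$ be a non-empty set of indices $i$ with $c(i)=j$. By \eqref{eq:disj}, the product $\prod_{i\in I}\bar a_i$ has odd order at the points of $\bar T_{\min I-1}$ and of $\bar T_{\max I}$. At least one of these two sets is non-empty because $q>1$. Hence the product is not a square. Thus $\rk_j(\alpha_0)\ge s$ for $j=1,\dots,q$. A curve of genus greater than $g$ is not covered by curves of genus $\le g$, so Theorem~\ref{thm:crit} applies.
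\end{proof}

\subsection{Smoothing}
\label{ss:smooth}
For the rest of this section we take $k=\CC$ and $K=\CC((\tau))$. Let $\theta$ be a form of degree $d$ whose coefficients are complex numbers algebraically independent over $\bar\QQ(\varepsilon)$. Consider the family
\[
\DDD:=\{p_0p_1\cdots p_M+\tau\theta=0\}.
\]
The coefficients of this equation are algebraically independent over $\bar\QQ$. We identify $H^1(\DDD_{\bar K},\ZZ/2)$ with the cohomology of the smooth complex curve $\DDD_\tau$, where $0<|\tau|\ll 1$. For a node $P\in\Delta^\flat$, let $\delta_P\in H_1(\DDD_\tau,\ZZ/2)$ be its vanishing cycle. Put
\[
\NNN:=\big\{\eta\in H^1(\DDD_\tau,\ZZ/2)\ \big|\ \text{$\eta(\delta_P)=1$ if and only if $P\in T$}\big\}.
\]

\begin{stheorem}[{\cite{B:mon}}]
\label{thm:mon}
The monodromy group of the family of all smooth plane curves of degree $d\ge 4$, acting on $H^1(\Delta,\ZZ/2)$, is the full symplectic group if $d$ is even. If $d$ is odd, it is the orthogonal group of a quadratic form whose polarization is the intersection form.
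\end{stheorem}

\begin{sclaim}
\label{claim:orb}
The set $\NNN$ meets every monodromy orbit of non-zero classes.
\end{sclaim}

\begin{proof}
The relations among the $\delta_P$ are generated by the relations $\sum_{P\in\Delta_i}\delta_P=0$. Since every $T\cap\Delta_i$ has even cardinality, $\NNN$ is non-empty. It is a coset of the annihilator $V$ of all vanishing cycles, and $0\notin\NNN$ because $T\ne\varnothing$. This proves the claim for even $d$, where there is only one orbit.

For odd $d$, by Witt's theorem there are two orbits, distinguished by the value of the quadratic form. If this form were constant on $\NNN$, then its polarization would vanish on $V$. But $V$ is the image of $H^1(\Delta^\flat,\ZZ/2)$, and the intersection form on it is non-zero because $\Delta_1$ has positive genus. So both values occur.
\end{proof}

\begin{slemma}
\label{lemma:smooth}
Let $\alpha\in\Br(\bar K(\PP^2))$ be a conic class that is unramified outside $\DDD_{\bar K}$ and has residue $\eta\in\NNN$ along $\DDD_{\bar K}$. Then $\mu_g(\alpha)\ge 2^s$.
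\end{slemma}

\begin{proof}
Enlarging $K$, we may assume the following. First, $\alpha=(a,b)$, where $a,b\in K(\PP^2)$ are units at the generic point of the special fiber. Second, $\alpha$ is unramified on $\PP^2_K\setminus\DDD_K$. Third, its residue along $\DDD_K$ has even order along every component of $\Delta^\flat$. Let $\alpha_0=(\bar a,\bar b)\in\Br(\CC(\PP^2))$ be the reduction of $\alpha$.

By the third condition and purity of the branch locus, the double cover $\eta$ extends to an \'etale cover of the smooth locus of $\DDD$ over $\OOO_K$. Let $\eta_i$ be its restriction to $\Delta_i\setminus\Sing(\Delta^\flat)$. A small loop in $\Delta_i$ around a node $P$ deforms to $\delta_P$. Hence, for $i\ge 1$, the cover $\eta_i$ is ramified exactly over $T\cap\Delta_i=T_{i-1}\cup T_i$.

We check that $\eta_i$ is the residue of $\alpha_0$ along $\Delta_i$. Let $A$ be the local ring of $\PP^2_{\OOO_K}$ at the generic point of $\Delta_i$. It is regular, with parameters $\pi$ and a local equation $u$ of $\DDD$. The residue of $\alpha$ at $(u)$ is represented by a unit of $A/(u)$. Lift it to a unit $v\in A$. Then $\alpha-(v,u)$ has trivial residue at all primes of height one, so it lies in $\Br(A)$ by \ref{ss:res}\ref{res2}. Reducing modulo $\pi$, we see that $\alpha_0-(\bar v,\bar u)$ is unramified along $\Delta_i$. So the residue of $\alpha_0$ is $\bar v|_{\Delta_i}=\eta_i$.

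Now Corollary~\ref{cor:spec} and Proposition~\ref{prop:nodal} give $\mu_g(\alpha)\ge\mu_g(\alpha_0)\ge 2^s$.
\end{proof}

\begin{proof}[Proof of Theorem~\xref{thm:main}]
Let $\alpha_X$ be the class of the generic fiber of $f$ and let $\eta_X\ne 0$ be its residue along the discriminant $\Delta$ (see \ref{ss:res}\ref{res3}). Since $\Delta$ is very general, there is an isomorphism of fields $\sigma:\CC\to\bar K$ over $\bar\QQ$ that takes an equation of $\Delta$ to the equation of $\DDD$. The automorphisms of $\CC$ that fix $\bar\QQ$ and the coefficients of this equation act on $H^1(\Delta,\ZZ/2)$ through the whole monodromy group. By Claim~\ref{claim:orb}, we can therefore choose $\sigma$ so that $\sigma(\eta_X)\in\NNN$. Then $\mu_g(\alpha_X)\ge 2^s$ by Lemma~\ref{lemma:smooth}. This proves \ref{main3}.

For $g=0$ we have $(e,q)=(3,4)$, which gives \ref{main1}. For $g=2$ we have $(e,q)=(4,7)$. So for \ref{main2} it remains to note that a surface not of general type is covered by curves of genus $\le 2$. This is clear for ruled and elliptic surfaces, which include Enriques and bielliptic ones. A projective K3 surface is covered by curves of genus one \cite[Appendix]{MoMu}. An abelian surface is the image under an isogeny of a principally polarized one, and the latter is covered by the translates of a component of its theta divisor.
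\end{proof}

\begin{proof}[Proof of Corollary~\xref{cor:mon}]
We follow a ruled multisection $S$ through the above proof, with $g=0$. Let $G(S)$ be the Galois group of the Galois closure of its function field over that of $\PP^2$. In Corollary~\ref{cor:spec}, the group $G(S_0)$ is a quotient of a decomposition subgroup of $G(S)$. Next, apply the proof of Theorem~\ref{thm:crit} to $S_0$, with $K$ so large that the Galois closure $\tilde L$ of $L=K(S_0)$ has group $G(S_0)$. In the notation of \eqref{eq:LQ}, the Galois group of $\tilde L\cdot Q$ over $Q$ is a subgroup of $G(S_0)$. It surjects onto $(\ZZ/2)^s$, because $E$ contains the square roots of $s$ independent classes of $k(\Gamma)^*/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\xref{cor:surf}]
Take $X$ as in Theorem~\ref{thm:main}; it exists by \ref{ss:res}\ref{res3}. Let $\Sigma$ be the preimage of the generic line through a point outside $\Delta$. It has rational points by Tsen's theorem, applied to a smooth fiber. A morphism $\beta$ that lifts to $\Sigma_F$ makes $F(\PP^1)$ the function field of a ruled splitting variety of degree $[F:\CC(u)]\cdot\deg\beta$. We have shown that $\mu_0(\alpha_X)\ge 2^{\lfloor d/12\rfloor}$.
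\end{proof}

\section{Diagonal conic bundles}

In this section we justify Example~\ref{ex:diag} and prove Theorem~\ref{thm:higher}.

\begin{setup}
\label{setup:diag}
Let $m\ge 2$ and $s\ge 1$, let $x_1,\dots,x_m$ be affine coordinates on $\PP^m$, and let $\varepsilon\in\CC$ be transcendental. Put $\gamma:=x_1^{m+1}+\dots+x_m^{m+1}+1$ and
\[
a:=\prod_{j=1}^4\prod_{i=1}^s(\gamma-j\varepsilon-i\varepsilon^2),\qquad
b:=\prod_{j=1}^4(\gamma-j\varepsilon-x_1\varepsilon^2).
\]
\end{setup}

\begin{proposition}
\label{prop:diag}
The class $\alpha=(a,b)\in\Br(\CC(\PP^m))$ satisfies $\mu_0(\alpha)\ge 2^s$.
\end{proposition}

\begin{proof}
Identify $\CC$ with an algebraic closure of $K=\bar\QQ((\varepsilon))$. We use Setup~\ref{setup:cl}, where $h$ is the $(m+1)$-st power of the equation of the hyperplane at infinity. Thus $t=\gamma/\varepsilon$ in affine coordinates. The Fermat hypersurface $\Gamma$ is smooth with trivial canonical class, so it is not uniruled.

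For $1\le j\le 4$ and $1\le i\le s$, the function $u:=t-j-i\varepsilon$ is a branch at $j$. Along it, $a$ has order one and $b$ has order zero. So the residue of $\alpha$ is
\[
b|_{u=0}=\varepsilon^5(i-x_1)\prod_{j'\ne j}\big(j-j'+\varepsilon(i-x_1)\big),
\]
and the limit residue is the class of $x_1-i$. On the affine part of $\Gamma$, the divisors $\{x_1=i\}$ are non-empty, reduced and pairwise disjoint. Hence these $s$ classes are independent, and $\rk_j(\alpha)\ge s$ for $j=1,\dots,4$. Now apply Theorem~\ref{thm:crit} with $g=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\xref{thm:higher}]
Put $s:=\lfloor n/(4m+4)\rfloor$. We may assume that $s\ge 1$. Then the polynomials $a$ and $b$ of Setup~\ref{setup:diag} have degree at most $n$. Let $\theta(x,y)$ be a quadratic form in $y_0,y_1,y_2$ whose entries are polynomials of degree $n$ in $x$, with all coefficients algebraically independent over $\bar\QQ(\varepsilon)$. There is an isomorphism of $\CC$ with an algebraic closure of $\CC((\tau))$ that takes an equation of $X$ to
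\[
y_0^2-ay_1^2-by_2^2+\tau\,\theta(x,y)=0.
\]
The reduction of this conic modulo $\tau$ is smooth and has class $(a,b)$. The assertion follows from Corollary~\ref{cor:spec} and Proposition~\ref{prop:diag}.
\end{proof}

\end{document}
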